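# The noncommutative motive of a Bernstein block

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solleveld proved that every Bernstein block of a reductive $p$-adic group has the same Hochschild homology as a twisted crossed product $\mathcal O(T)\rtimes\mathbb C[W,\natural]$. We prove that the two algebras have isomorphic noncommutative motives, with integral coefficients. The same block of the Braverman–Kazhdan asymptotic Hecke algebra also has this motive. Hence all additive invariants of the three algebras agree, including algebraic K-theory.

## 1. Introduction

Let $G$ be a connected reductive group over a non-archimedean local field, and let $\mathfrak s=[L,\sigma]$ be an inertial class with $\sigma$ unitary. Let $T$ be the torus of unramified characters of $L$. With the finite group $W=W(L,\mathfrak s)$ and the cocycle $\natural_{\mathfrak s}$ of [S1], put
$$A_{\mathfrak s}=\mathcal O(T)\rtimes\mathbb C[W,\natural_{\mathfrak s}].$$
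Let $\mathcal H(G)\subset\mathcal J(G)$ be the Hecke algebra and the asymptotic Hecke algebra of [BK]. Fix a compact open subgroup $K$ such that every irreducible representation in the block has a nonzero $K$-fixed vector.

### Best previous results

* Solleveld [S1, Theorem B] proved $HH_*(\mathcal H(G)^{\mathfrak s})\cong HH_*(A_{\mathfrak s})$, with analogues for cyclic homology and for the Schwartz algebra. He later proved the integral analogue for the topological K-theory of $C_r^*(G)$ [S4]. Clare and Crisp [CC] gave another formula for that K-theory.
* The inclusion $\mathcal H(G)\subset\mathcal J(G)$ is an isomorphism on $HH_0$, by the appendix to [BDD] for the Iwahori block and by Suzuki [Su] for all blocks. Dawydiak [D, Theorem 12] proved this for all $HH_n$ when $G$ is an inner form of $GL_m$.
* Bartels and Lück [BL] described the algebraic K-theory of $\mathcal H(G)$ in terms of the building and compact open subgroups. That description does not involve $T$ and $W$.

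### New results

Write $U$ for Tabuada's universal additive invariant, recalled in §2.

**Theorem A.** *For every $G$ and every $\mathfrak s$:*

1. *the inclusion induces an isomorphism $U(\mathcal H(G,K)^{\mathfrak s})\to U(\mathcal J(G,K)^{\mathfrak s})$;*
2. *there is an isomorphism $U(A_{\mathfrak s})\to U(\mathcal H(G,K)^{\mathfrak s})$.*

*On finite length representations, the second isomorphism is given by formula (8.1), which is the recipe for the map $\zeta^\vee$ of [S1].*

**Corollary B.**

1. *For every additive invariant $\mathbb E$ and every unital $\mathbb C$-algebra $B$,*
$$\mathbb E(A_{\mathfrak s}\otimes B)\cong\mathbb E(\mathcal H(G,K)^{\mathfrak s}\otimes B)\cong\mathbb E(\mathcal J(G,K)^{\mathfrak s}\otimes B).$$
2. *In algebraic K-theory, $K_n(\mathcal H(G))\cong\bigoplus_{\mathfrak s}K_n(A_{\mathfrak s})$ for all $n$. The summand $K_n(A_{\mathfrak s})$ is the K-theory of $\natural_{\mathfrak s}$-twisted $W$-equivariant algebraic vector bundles on $T$.*
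3. *For every $G$, the inclusion $\mathcal H(G)\subset\mathcal J(G)$ is an isomorphism on $HH_n$, $HC_n$ and $K_n$ for all $n$.*

The Hecke algebra statement of [S1, Theorem B] is the case $\mathbb E=HH$, $B=\mathbb C$. We make no claim about Schwartz algebras. Theorem A(2) cannot be strengthened to a derived equivalence (§8).

The main tool is the following criterion. Call an algebra *regular* if it has finite global dimension, and let $\mathrm R(A)$ be the Grothendieck group of finite-dimensional right $A$-modules.

**Theorem C.** *Let $Z$ be a finitely generated commutative $\mathbb C$-algebra, and let $A,B$ be regular module-finite $Z$-algebras. Let $\xi=[N^+]-[N^-]$, where $N^\pm$ are $Z$-central $(B,A)$-bimodules that are finitely generated and projective over $B$. If*
$$\xi^*:\mathrm R(B)\to\mathrm R(A),\qquad [S]\mapsto[S\otimes_BN^+]-[S\otimes_BN^-],$$
*is bijective, then $\xi:U(A)\to U(B)$ is an isomorphism.*

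Baum and Nistor [BN] proved a criterion of this kind for periodic cyclic homology. For motives of finite-dimensional algebras see [TV]. We also borrow the residue description of Hecke algebras from [GKV], the reduction to graded Hecke algebras from [L, S2], and parameter scaling from [O]. The local analysis in §4 follows [Su].

Modules are right modules unless stated otherwise.

## 2. Proof of Theorem C

The group $\operatorname{Hom}(U(A),U(B))$ is $K_0$ of the derived category of those complexes of $(B,A)$-bimodules that are perfect over $B$. Composition is the derived tensor product. A morphism $\xi$ induces $\xi^*=-\otimes^L_B\xi:\mathrm R(B)\to\mathrm R(A)$.

An additive invariant is a Morita invariant functor on dg categories that turns semiorthogonal decompositions into direct sums. Every additive invariant factors through $U$. Examples are algebraic K-theory, $HH$, $HC$, $HP$, $THH$ and $TC$. Tensoring with a fixed algebra, or passing to opposite algebras, preserves isomorphisms of motives. See [T] for these facts.

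If $B$ is Noetherian and regular, then $\operatorname{Hom}(U(A),U(B))$ is $K_0$ of the abelian category of $(B,A)$-bimodules that are finitely generated over $B$.

Steps 1–3 below do not use regularity. We write $G_*$ for the K-theory of finitely generated modules, and use the dévissage, additivity and localization theorems of [Q].

**Step 1.** *Replace $Z$ by a field $k$ of characteristic zero. If $\xi^*$ is bijective on $G_0$ after extending scalars to $\bar k$, then $\xi^*:G_*(B)\to G_*(A)$ is bijective.*

Let $\bar A,\bar B$ be the quotients by the radicals. Let $\bar N^\pm$ be the associated graded of $\bar B\otimes_BN^\pm$ for the $\operatorname{rad}(A)$-adic filtration. By dévissage and additivity, our map is the map $K_*(\bar B)\to K_*(\bar A)$ given by $x=[\bar N^+]-[\bar N^-]$.

For two semisimple $k$-algebras, extension of scalars embeds the Grothendieck group of bimodules in the group of integer matrices indexed by their simple modules over $\bar k$. Tensor product becomes matrix multiplication, and $k$-linear duality becomes transposition.

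By hypothesis the matrix of $x$ is invertible over $\mathbb Z$. Hence so are the matrices of $xx^t$ and $x^tx$. By Cayley–Hamilton, their inverses are integer polynomials in $xx^t$ and $x^tx$, so they are classes of virtual bimodules. Thus $x$ has a left and a right inverse as a virtual bimodule, and it induces an isomorphism on $K_*$.

**Step 2.** *For every prime $\mathfrak p\subset Z$, the fibres over $k=k(\mathfrak p)$ satisfy the hypothesis of Step 1.*

For maximal ideals this holds because $\xi^*$ respects the decomposition $\mathrm R(A)=\bigoplus_{\mathfrak m}G_0(A/\mathfrak mA)$.

In general, consider the following data over $\bar k$: the radicals of both algebras, isomorphisms of the quotients with products of matrix algebras, and composition series of $S\otimes_BN^\pm$ for all simple $S$. These data are defined, with free subquotients, over a finitely generated $Z/\mathfrak p$-subalgebra $Z'\subset\bar k$. Specializing along any homomorphism $Z'\to\mathbb C$ shows that the matrix of $\xi^*$ over $\bar k$ equals its matrix at a maximal ideal.

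**Step 3.** *Let $\Phi\subset\operatorname{Spec}Z$ be closed under specialization. Then $\xi^*$ is bijective on the K-theory of finitely generated modules supported in $\Phi$.*

Filter these categories by dimension of support. The functors $-\otimes_BN^\pm$ are exact and preserve the filtration. By dévissage, the K-theory of the $d$-th quotient is
$$\bigoplus_{\mathfrak p\in\Phi,\ \dim Z/\mathfrak p=d}G_*(A\otimes_Zk(\mathfrak p)),$$
and likewise for $B$. Steps 1 and 2, the localization sequences and the five lemma give the claim.

**Step 4.** Let $C$ be $A$ or $B$. We have $\mathrm R(C^{op}\otimes B)=\mathrm R(C^{op})\otimes\mathrm R(B)$, and similarly for $A$. So Step 3 applies to the $Z\otimes Z$-algebras $C^{op}\otimes A$, $C^{op}\otimes B$ and the bimodules $C^{op}\otimes N^\pm$.

Take for $\Phi$ the primes whose quotient ring is finite over the first factor $Z$. The finitely generated modules supported in $\Phi$ are exactly the bimodules finitely generated over $C$. Since $C$ is regular, Step 3 in degree zero says that
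$$-\circ\xi:\operatorname{Hom}(U(B),U(C))\to\operatorname{Hom}(U(A),U(C))$$
is bijective. Surjectivity for $C=A$ gives $\eta$ with $\eta\xi=1$. Injectivity for $C=B$ then gives $\xi\eta=1$. ∎

**Remark 2.1.** Suppose $A$ is projective over $Z$. Then the class of any $Z$-central bimodule finitely generated over $B$ has the form required in Theorem C. Indeed, resolve it by finite free $B\otimes_ZA^{op}$-modules, and truncate using the regularity of $B$.

## 3. Standard facts about $G$

For a Levi subgroup $M$, let $X(M)$ be its torus of unramified characters. Write $\chi=\chi_u\chi_+$ for the polar decomposition.

For a parabolic $Q$ with Levi factor $M$, let $\Sigma(Q)$ be its set of reduced roots. A root $\alpha$ determines a Levi subgroup $M_\alpha\supset M$ and a character $x_\alpha$ of $X(M)$ with kernel $X(M_\alpha)$. We orient $x_\alpha$ so that the closed positive chamber of $Q$ is $\{|x_\alpha|\ge1\text{ for all }\alpha\in\Sigma(Q)\}$.

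Let $\delta$ be a unitary discrete series representation of $M$. Let $\Gamma(M,\delta)$ be the finite group of transformations
$$\chi\mapsto\chi_0\,n(\chi),\qquad n\in N_G(M),\quad n\delta\cong\delta\otimes\chi_0 .$$
Here $\chi_0$ is necessarily unitary, and $W=\Gamma(L,\sigma)$.

**(F1)** (Bernstein [B].) Let $\Pi$ be a finitely generated progenerator of the block. Then $\mathcal E=\operatorname{Hom}_G(\Pi,-)$ identifies the block with modules over $H=\operatorname{End}_G(\Pi)$. The algebra $H$ is regular, and finite over its centre $Z=\mathcal O(T)^W$. One may take $\Pi=\mathcal H(G)^{\mathfrak s}e_K$ or $\Pi=I_P^G(\sigma\otimes\mathcal O(T))$.

**(F2)** ([Wa, IV.1–IV.3].) The representation $I_Q^G(\delta\otimes\chi)$ is irreducible for generic $\chi$. The intertwining operators $\mathsf J_{Q'|Q}$ are rational in $\chi$ and nonzero wherever regular. They factor along minimal galleries.

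If $Q,Q'$ are adjacent across $\alpha$, the operator is induced from $M_\alpha$ and depends only on $x_\alpha(\chi)$. For unitary $\chi$ its adjoint is $\mathsf J_{Q|Q'}$. Moreover $\mathsf J_{Q|Q'}\mathsf J_{Q'|Q}$ is a scalar function $j_\alpha$, a positive multiple of $\mu_\alpha^{-1}$. Consequently, near any unitary point, a rational scalar multiple of $\mathsf J_{Q'|Q}$ is regular and invertible.

**(F3)** (Harish-Chandra and Silberger [Si1, Theorem 5.5.3.2], [Si2].) For unitary $\chi$, the stabilizer of $\chi$ in $\Gamma(M,\delta)$ is $\Gamma^\circ_\chi\rtimes\mathfrak r_\chi$. Here $\Gamma_\chi^\circ$ is the Weyl group of the root system $\{\alpha:\mu_\alpha(\chi)=0\}$. The normalized self-intertwining operators attached to $\Gamma_\chi^\circ$ are scalars. Those attached to $\mathfrak r_\chi$ form a basis of $\operatorname{End}_GI_Q^G(\delta\otimes\chi)$.

**(F4)** ([Wa, III.4.1], [R, Chapter VII].) Every irreducible tempered representation is a summand of some $I_Q^G\delta$, with $(M,\delta)$ unique up to conjugacy. The standard modules are the $I_Q^G(\tau\otimes\chi_+)$ with $\tau$ irreducible tempered and $\chi_+$ strictly positive. Indexed by conjugacy classes of these data, they form a $\mathbb Z$-basis of the Grothendieck group.

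**(F5)** (Harish-Chandra and Silberger; see [He, 1.3, 1.6, 1.8].) For the cuspidal pair $(L,\sigma)$, factoring Silberger's formula for $\mu_\alpha$ gives
$$j_\alpha=\kappa_\alpha^2c_\alpha c_{-\alpha},\qquad c_\alpha=\prod_{f\in\mathcal F_\alpha}\frac{1-e^{-k_f}f}{1-f}.$$
Here $\kappa_\alpha>0$, and $\mathcal F_\alpha$ is a finite set of functions $\zeta x_\alpha$ with $|\zeta|=1$. Also $\mathcal F_{-\alpha}=\mathcal F_\alpha^{-1}$ and $k_f=k_{f^{-1}}>0$. These data are determined by $j_\alpha$, so they are $W$-equivariant.

We call the divisors $D_f=\{f=1\}$ *mirrors*. The operators $\mathsf J$ are regular off the mirrors, and $\Sigma=\{\alpha:\mathcal F_\alpha\ne\emptyset\}$ is a root system.

One further input, a theorem of Solleveld, is stated as Theorem 6.2.

## 4. The asymptotic algebra

Let $\Pi$ be any progenerator as in (F1). Fix a discrete pair $\mathfrak d=(M,\delta)$ whose induction lies in the block. Put
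$$X=X(M),\qquad\Gamma=\Gamma(M,\delta),\qquad V_Q=\mathcal E\big(I_Q^G(\delta\otimes\mathcal O(X))\big).$$
Each $V_Q$ is a vector bundle on $X$ with an action of $H$. In this section endomorphisms of these bundles act on the right.

By (F2), the generic fibres of the $V_Q$ are isomorphic and absolutely simple. So their endomorphism algebras over $\mathbb C(X)$ are canonically one algebra $\mathcal B_{\rm gen}$, which is spanned by the image of $H$. The group $\Gamma$ acts on $\mathcal B_{\rm gen}$ by the unique semilinear automorphisms that fix this image.

By (F2), there are finite sets $S_\alpha=S_{-\alpha}^{-1}\subset\mathbb C^\times$, disjoint from the unit circle, with the following property. If $Q,Q'$ are adjacent across $\alpha$, the orders $\operatorname{End}V_Q$ and $\operatorname{End}V_{Q'}$ agree wherever $x_\alpha\notin S_\alpha$.

Let $X_Q$ be the complement of the divisors $x_\alpha=z$ with $\alpha\in\Sigma(Q)$, $z\in S_\alpha$ and $|z|<1$. It contains the closed positive chamber of $Q$, so the sets $X_Q$ cover $X$. A minimal gallery shows that $\operatorname{End}V_Q=\operatorname{End}V_{Q'}$ on $X_Q\cap X_{Q'}$.

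These orders therefore glue to an Azumaya algebra $\mathcal B\subset\mathcal B_{\rm gen}$ over $\mathcal O(X)$. Its stalk at $\chi$ is that of $\operatorname{End}V_Q$, for any $Q$ whose closed chamber contains $\chi$. In particular $\mathcal B$ is $\Gamma$-stable. Define
$$J_{\mathfrak d}=\mathcal B^\Gamma,\qquad J=\prod_{\mathfrak d}J_{\mathfrak d},$$
where $\mathfrak d$ runs over the finitely many pairs up to conjugacy and unitary unramified twist. There is a homomorphism $H\to J$. It makes $J$ a finite $Z$-algebra, because the cuspidal support map $X\to T/W$ is finite.

By definition, $\mathcal J(G)$ consists of the Schwartz functions whose Fourier transforms are rational, and regular on closed positive chambers. For $\Pi=\mathcal H(G)^{\mathfrak s}e_K$, the Plancherel theorem therefore identifies $H^{op}\to J^{op}$ with $\mathcal H(G,K)^{\mathfrak s}\subset\mathcal J(G,K)^{\mathfrak s}$; see [Su, Proposition 4.1].

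**Proposition 4.1.** *The algebra $J$ is regular. Its simple modules restrict to the standard modules of $H$, each occurring once. The tempered ones are those lying over unitary points.*

*Proof.* Fix $\chi\in X$, and choose $Q$ whose closed chamber contains $\chi$. Let $\hat{\mathcal O}$ be the complete local ring at $\chi$, and $V_\chi$ the fibre of $V_Q$. The completion of $J_{\mathfrak d}$ at $\Gamma\chi$ is $\hat J=(\operatorname{End}\hat V_Q)^{\Gamma_\chi}$.

The group $\Gamma_\chi$ acts projectively and semilinearly on $\hat V_Q$. Since $1+\hat{\mathfrak m}$ is uniquely divisible, we may take the cocycle to be constant. Averaging then gives an equivariant isomorphism $\hat V_Q\cong\hat{\mathcal O}\otimes V_\chi$.

Let $M'\supset M$ be the Levi subgroup whose roots are those with $|x_\alpha(\chi)|=1$. Then $\Gamma_\chi$ is the stabilizer of $\chi_u$ computed in $M'$. Up to scalars, its operators on $V_\chi$ are induced from its operators on $I_{Q\cap M'}^{M'}(\delta\otimes\chi_u)$.

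Apply (F3) to $M'$. It gives $\Gamma_\chi=\Gamma^\circ\rtimes\mathfrak r$, where $\Gamma^\circ$ is a reflection group acting on $V_\chi$ by scalars. Moreover $V_\chi$ is a faithful module over a twisted group algebra $\mathbb C[\mathfrak r,\omega]$. Hence
$$\hat J=(\hat{\mathcal O}^{\Gamma^\circ}\otimes\operatorname{End}V_\chi)^{\mathfrak r}.$$
By faithfulness, $\hat{\mathcal O}^{\Gamma^\circ}\otimes V_\chi$ is a progenerator for $\hat{\mathcal O}^{\Gamma^\circ}\rtimes\mathbb C[\mathfrak r,\omega]$, and $\hat J$ is its endomorphism ring. That crossed product has global dimension $\dim X$, by the theorems of Chevalley and Maschke. So $J$ is regular.

The simple $\hat J$-modules are the multiplicity spaces of $\mathbb C[\mathfrak r,\omega]$ in $V_\chi$. By (F3) these are the standard modules induced from $\tau\otimes\chi_+$, where $\tau$ runs over the distinct irreducible summands of $I_{Q\cap M'}^{M'}(\delta\otimes\chi_u)$. By (F4), each standard module arises exactly once as $\mathfrak d$ and $\Gamma\chi$ vary. ∎

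By (F4), restriction $\mathrm R(J)\to\mathrm R(H)$ is bijective. Theorem C, applied to the bimodule $J$, shows that
$$[J]:U(H)\xrightarrow{\ \sim\ }U(J).\tag{4.1}$$
This proves Theorem A(1).

## 5. A deformation from $H$ to the crossed product

For each parabolic $P'$ with Levi factor $L$, put $\Pi_{P'}=I_{P'}^G(\sigma\otimes\mathcal O(T))$. This is a free $\mathcal O(T)$-module. From now on $\Pi=\Pi_P$ for a fixed $P$, and $\Sigma^+=\Sigma\cap\Sigma(P)$.

### The crossed product

By (F2) and (F5), the operators
$$\mathsf J^\circ_{P''|P'}=\Big(\prod_{\alpha\in\Sigma(P'')\setminus\Sigma(P')}\kappa_\alpha c_\alpha\Big)^{-1}\mathsf J_{P''|P'}$$
compose transitively. They are regular and unitary at unitary points. We use them to regard all $\Pi_{P'}$ as lattices in $\Pi_{\rm gen}=\Pi\otimes_{\mathcal O(T)}\mathbb C(T)$. If $\Sigma\cap\Sigma(P')=\Sigma^+$, then $\Pi_{P'}=\Pi$.

Let $K_0$ be a special maximal compact subgroup in good position. Normalize Haar measures invariantly under $K_0$, as in [Wa]. Consider triples $(n,w,\phi)$ with $n\in N_G(L)\cap K_0$, $w\in W$, and $\phi$ an invertible operator satisfying
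$$\phi\circ(\sigma\otimes t)(l)=(\sigma\otimes wt)(nln^{-1})\circ\phi\qquad(t\in T,\ l\in L).$$
Modulo the triples $(l,1,\sigma(l))$ with $l\in L\cap K_0$, these form a central extension $\tilde W$ of $W$ by $\mathbb C^\times$.

Transport of structure along $y\in\tilde W$ maps $\Pi_{P'}$ to $\Pi_{yP'}$ and commutes with $\mathsf J^\circ$. So $\tilde W$ acts on $\Pi_{\rm gen}$ by semilinear $G$-automorphisms. Let $A$ be the twisted crossed product generated by $\mathcal O(T)$ and $\tilde W$.

By [S2, Theorem A], $H_{\rm gen}=H\otimes_Z\operatorname{Frac}Z$ is $\mathbb C(T)\rtimes\mathbb C[W,\natural_{\mathfrak s}^{-1}]$. By a dimension count, lifts to $\tilde W$ of the elements of $W$ form a $\mathbb C(T)$-basis of $H_{\rm gen}$. Thus the class of $\tilde W$ equals $\natural_{\mathfrak s}^{-1}$ in $H^2(W,\mathbb C(T)^\times)$.

The quotient $\mathbb C(T)^\times/\mathcal O(T)^\times=\operatorname{Div}T$ is a permutation module, so its $H^1$ vanishes. The two classes therefore agree already in $H^2(W,\mathcal O(T)^\times)$. Hence
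$$A^{op}\cong A_{\mathfrak s}.$$

### Residue conditions

For $h\in H_{\rm gen}$ and $y\in\tilde W$, write $h(y)y$ for the component of $h$ in $\mathbb C(T)y$. Put $\operatorname{inv}(y)=\Sigma^+\setminus y\Sigma^+$ and $\ell(y)=|\operatorname{inv}(y)|$. Set
$$p_\alpha=\prod_{f\in\mathcal F_\alpha}(1-e^{-k_f}f),\qquad p_y=\prod_{\alpha\in\operatorname{inv}(y)}p_\alpha,\qquad\Delta=\prod_{\alpha\in\Sigma^+}\prod_{f\in\mathcal F_\alpha}(1-f).$$

For a prime divisor $D\subset T$, let $\mathcal O_D$ and $\Pi_D$ be the localizations at its generic point. Let $I_D\subset W$ be its pointwise stabilizer. Then $|I_D|\le2$.

If $I_D\ne1$, then $D$ is a coset of a subtorus through a unitary point. In that case (F3) shows that $I_D$ acts on $\Pi_D/\mathfrak m_D\Pi_D$ by scalars exactly when $D$ is a mirror. Every mirror has $I_D\ne1$. For a mirror $D$, let $s_D\in\tilde W$ be the lift of the generator of $I_D$ that acts trivially on this quotient. It is an involution.

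**Proposition 5.1.** *An element $h\in H_{\rm gen}$ lies in $H$ if and only if, for all $y\in\tilde W$:*

* **(H1)** $h(y)\in p_y\Delta^{-1}\mathcal O(T)$;
* **(H2)** $h(y)+h(s_Dy)$ *has no pole along $D$, for every mirror $D$.*

*Proof.* Since $\Pi$ is free, $h\in H$ if and only if $h\Pi\subset\Pi_D$ for every prime divisor $D$. Fix $D$. The condition at $D$ is stable under left multiplication by $\mathcal O_D$ and right multiplication by $\mathcal O(T)$.

Choose $g\in\mathcal O(T)$ such that the functions $w(g)|_D$ are distinct for distinct cosets $I_Dw$. By the Chinese remainder theorem, the projection of $H_{\rm gen}$ onto the components of any one coset is a polynomial, with coefficients in $\mathcal O_D$, in right multiplication by $g$. So we may treat each coset separately.

Suppose $I_D=1$. The condition is $h(y)\Pi_{yP}\subset\Pi_D$, which says that $h(y)\mathsf J^\circ_{P|yP}$ is regular along $D$. As $D$ is not a mirror, $\mathsf J_{P|yP}$ is regular and nonzero along $D$. So the condition is $h(y)\in p_y\mathcal O_D$.

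Suppose $|I_D|=2$. Lift its generator to an involution $s$, taking $s=s_D$ if $D$ is a mirror. All the lattices $\Pi_{P'}$ agree at $D$, and all $p_y$ are units there. The condition is that $a+bs$ preserves $\Pi_D$, where $a=h(y)$ and $b=h(sy)$.

This operator acts on the $\pm1$-eigenvectors of $s$ by $a\pm b$. If $D$ is not a mirror, both signs occur modulo $\mathfrak m_D$, so the condition is $a,b\in\mathcal O_D$. If $D$ is a mirror, choose a uniformizer $x$ with $s(x)=-x$. The $(-1)$-eigenvectors are then exactly $x$ times the $(+1)$-eigenvectors. So the condition is $a+b\in\mathcal O_D$ and $x(a-b)\in\mathcal O_D$.

Together these conditions are (H1) and (H2). ∎

### The deformation

Let $\Lambda$ be the ring of germs of holomorphic functions of $\epsilon$ along $[0,1]$. It is a principal ideal domain with maximal ideals $(\epsilon-a)$, $a\in[0,1]$. A subscript $\Lambda$ denotes $-\otimes\Lambda$. For a $\Lambda$-module $\mathbf E$, put $\mathbf E_a=\mathbf E/(\epsilon-a)\mathbf E$.

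Define $\mathbf p_\alpha,\mathbf p_y,\mathbf c_\alpha$ by replacing each $k_f$ with $\epsilon k_f$, and put $\mathbf c_y=\prod_{\alpha\in\operatorname{inv}(y)}\mathbf c_\alpha$. Let $\mathbf H\subset A[\Delta^{-1}]_\Lambda$ be defined by (H1) and (H2), with $\mathbf p_y$ and $\mathcal O(T)_\Lambda$ in place of $p_y$ and $\mathcal O(T)$.

**Lemma 5.2.** *$\mathbf H$ is an algebra. It contains elements $\mathbf T_y=\mathbf c_yy+(\text{terms of smaller length})$. Any such elements, one for each element of $W$, form a left $\mathcal O(T)_\Lambda$-basis. Moreover $\mathbf H_1=H$ and $\mathbf H_0=A$.*

*Proof.* Let $\mathcal D$ consist of those $h\in H_{\rm gen}$ that satisfy (H2) and have all $h(y)\in\Delta^{-1}\mathcal O(T)$. By the preceding proof, $\mathcal D$ is the stabilizer in $A[\Delta^{-1}]$ of $\bigcap_{D\text{ mirror}}\Pi_D$. So it is an algebra. Since $\mathbf p_y$ and $\Delta$ are coprime,
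$$\mathbf H=\mathcal D_\Lambda\cap\sum_y\mathcal O(T)_\Lambda[\Delta^{-1}]\,\mathbf p_y\,y .$$
The second space is also an algebra, because $\operatorname{inv}(yy')\subset\operatorname{inv}(y)\cup y\operatorname{inv}(y')$.

Let $\alpha$ be simple in $\Sigma^+$, and let $s\in\tilde W$ have linear part $s_\alpha$. Expand $\mathbf c_\alpha=r_0+\sum_fr_f/(1-f)$ in partial fractions, with $r_0,r_f\in\Lambda$. Then
$$\mathbf T_s=\Big(r_0+\sum_{f\in\mathcal F_\alpha}\frac{r_f}{1-f}(1-s_{D_f})\Big)s$$
lies in $\mathbf H$, has leading term $\mathbf c_\alpha s$, and equals $s$ at $\epsilon=0$. In general write $y=s_1\cdots s_{\ell(y)}y_0$ with $\ell(y_0)=0$, and put $\mathbf T_y=\mathbf T_{s_1}\cdots\mathbf T_{s_{\ell(y)}}y_0$.

Now let $h\in\mathbf H$, and let $y$ have maximal length in its support. If $D$ is a mirror of a root in $\Sigma^+\setminus\operatorname{inv}(y)$, then $\ell(s_Dy)>\ell(y)$. So $h(s_Dy)=0$, and $h(y)$ has no pole along $D$ by (H2). With (H1) this gives $h(y)\in\mathbf c_y\mathcal O(T)_\Lambda$. Subtracting a multiple of $\mathbf T_y$ and repeating proves the basis statement.

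The same argument at $\epsilon=1$, with Proposition 5.1, gives $\mathbf H_1=H$. At $\epsilon=0$ the basis we constructed becomes $\{y\}$, so $\mathbf H_0=A$. ∎

### Levi subgroups

Call a Levi subgroup $M\supset L$ *standard* if it is a Levi factor of a parabolic $Q$ containing some $P'$ with $\Sigma\cap\Sigma(P')=\Sigma^+$. Every inducing datum for our block is conjugate to one in which $M$ is standard and the inducing representation has inertial support $[L,\sigma]_M$. To see this, first arrange the inertial support, then conjugate by $\tilde W$.

For standard $M$, we denote the objects constructed above for $M$ by a subscript $M$. Since $\Pi=\Pi_{P'}$ is induced from $M$, we get $H_M\subset H$, compatibly with $\tilde W_M\subset\tilde W$. Also
$$\mathcal E(I_Q^G\pi)=\mathcal E_M(\pi)\otimes_{H_M}H,$$
since both sides preserve colimits and they agree on the progenerator.

The length function of $M$ is the restriction of $\ell$, so $\mathbf H_M\subset\mathbf H$. Each coset $W_My$ has a representative with $\operatorname{inv}(y)\cap\Sigma_M=\emptyset$, and then $\ell(vy)=\ell(v)+\ell(y)$ for $v\in W_M$. By Lemma 5.2 the products $\mathbf T_v\mathbf T_y$ form a basis. So $\mathbf H$ is free as a left $\mathbf H_M$-module.

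Twisting $M$-representations by $\chi\in X(M)$ corresponds to the automorphism of $H_M$ that translates functions on $T$ by $\chi$ and fixes $\tilde W_M$. If $y\in\tilde W$ normalizes $M$ and $\Sigma_M^+$, then transporting $M$-representations along $y$ corresponds to conjugation by $y$. Both kinds of automorphism preserve (H1) and (H2), so they act on $\mathbf H_M$.

## 6. Deforming modules

Let $\mathfrak t=\operatorname{Lie}T$, with real form $\mathfrak t_{\mathbb R}$ corresponding to positive characters. Let $t=ue^\lambda\in T$, with $u$ unitary and $\lambda\in\mathfrak t_{\mathbb R}$. We say that an $\mathbf H$-module has *type $t$* if each $z\in Z$ acts by $z(ue^{\epsilon\lambda})\in\Lambda$. This depends only on $Wt$. We describe these modules by Lusztig's reduction.

Let $\Phi_u\subset\Sigma$ be the set of roots having a mirror through $u$. For $\alpha\in\Phi_u$, denote that mirror by $D_f$. Put $s_\alpha=s_{D_f}$ and $k_\alpha=k_f$, and define a linear form $a_\alpha$ by $f(ue^\nu)=e^{a_\alpha(\nu)}$.

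The $s_\alpha$ act trivially on the fibre of $\Pi$ at $u$, so they generate a copy of $W(\Phi_u)$ in $\tilde W_u$. Thus $\tilde W_u=W(\Phi_u)\rtimes\tilde W_u^+$, where $\tilde W_u^+$ is the stabilizer of $\Phi_u^+=\Phi_u\cap\Sigma^+$. For $\alpha$ simple in $\Phi_u^+$, put
$$\rho_\alpha=s_\alpha+\epsilon k_\alpha a_\alpha^{-1}(1-s_\alpha).$$
These elements, together with $\tilde W_u^+$ and $\mathcal O(\mathfrak t)_\Lambda$, generate the twisted graded Hecke algebra $\mathbb H_u$ with parameters $\epsilon k$ (see [L]). In particular the $\rho_\alpha$ and $\tilde W_u^+$ generate a copy $\rho(\tilde W_u)$ of $\tilde W_u$, which at $\epsilon=0$ is $\tilde W_u$ itself. The cross relations are
$$\rho_\alpha g-s_\alpha(g)\rho_\alpha=\epsilon k_\alpha\frac{g-s_\alpha(g)}{a_\alpha}\qquad(g\in\mathcal O(\mathfrak t)).\tag{6.1}$$

Choose a closed $W$-stable ball $\mathfrak b\subset\mathfrak t_{\mathbb R}$ containing $\lambda$. Extend the coefficients of $\mathbf H$ to germs of holomorphic functions along $(Wu)e^{\mathfrak b}\times[0,1]$, and call the result $\mathbf H^{an}$. By the argument of Lemma 5.2, it is again described by (H1) and (H2).

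This extension does not change the category of modules of type $t$. Indeed, the equations $z=z(ue^{\epsilon\lambda})$ define a scheme finite over $\Lambda$, all of whose closed points lie in that compact set.

Let $e_u\in\mathbf H^{an}$ be the characteristic function of the component containing $u$. For $u'\in Wu$, choose $y$ with $yu=u'$ and $y\Phi_u^+=\Phi_{u'}^+$. Both $ye_u$ and $e_uy^{-1}$ satisfy (H1) and (H2). So $e_u$ is a full idempotent.

On the component of $u$, the function $\mathbf c_\alpha$ is a unit if $\alpha\notin\Phi_u$, and is a unit times $(a_\alpha-\epsilon k_\alpha)/a_\alpha$ otherwise. Thus the $\rho_\alpha$ satisfy (H1) and (H2) there. The leading term argument, now with the length function of $\Phi_u$, shows that $e_u\mathbf H^{an}e_u$ is $\mathbb H_u$ with holomorphic coefficients.

Finally, $\nu\mapsto ue^\nu$ induces an open embedding of a neighbourhood of $\mathfrak b/W_u$ in $\mathfrak t/W_u$ into $T/W$. We conclude:

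> The functor $\mathbf E\mapsto\mathbf Ee_u$ is a $\Lambda$-linear equivalence from $\mathbf H$-modules of type $t$ to $\mathbb H_u$-modules with central character $W_u\epsilon\lambda$.

Let $\mathrm R_{\rm un}(A)\subset\mathrm R(A)$ be spanned by the modules with unitary weights. By Clifford theory it is the direct sum, over representatives $u$ of the unitary orbits, of the Grothendieck groups of the twisted group algebras defined by $\tilde W_u$.

For a finite-dimensional $H$-module $E$ with central character $Wt$, let $E^0\in\mathrm R_{\rm un}(A)$ be the class corresponding to the restriction of $Ee_u$ to $\rho(\tilde W_u)$. Extend this map additively.

**Lemma 6.1.**

1. *Let $\mathbf E$ have type $t$ and be finitely generated over $\Lambda$. Let $[\mathbf E]_a$ be the class of its derived fibre at $a$. Then $[\mathbf E]_0=([\mathbf E]_1)^0$.*
2. *Let $E$ be a simple $H$-module with central character $Wt$. Up to isomorphism there is exactly one $\Lambda$-free module $\mathbf E$ of type $t$ such that $\mathbf E_1\cong E$ and $\mathcal O(T)$ acts semisimply on $\mathbf E_0$. Its endomorphism ring is $\Lambda$.*

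*Proof.* (1) Decompose $\mathbf Ee_u$ under $\rho(\tilde W_u)$. Each multiplicity space is a finitely generated $\Lambda$-module. The Euler characteristic of its derived fibre at any $a$ equals its rank.

(2) The semisimplicity condition says that linear forms on $\mathfrak t$ act on $\mathbf Ee_u$ by operators divisible by $\epsilon$. Divide them by $\epsilon$. By (6.1), this identifies the modules in question with $\Lambda$-free modules over $C_\Lambda$. Here $C$ is the finite-dimensional quotient of $(\mathbb H_u)_1$ at the central character $W_u\lambda$.

The module $Ee_u\otimes\Lambda$ gives existence, and its endomorphism ring is $\Lambda$. For uniqueness, note that idempotents of $C$ have constant rank along $[0,1]$. So every fibre is the simple module $Ee_u$. Hence $\operatorname{rad}C$ acts by zero, and the module is $Ee_u\otimes\Lambda$. ∎

**Theorem 6.2** (Solleveld). *The map $E\mapsto E^0$ is an isomorphism from the Grothendieck group of finite length tempered representations in the block onto $\mathrm R_{\rm un}(A)$.*

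This combines two published statements.

* A simple $H$-module $E$ is tempered if and only if the graded Hecke algebra module $Ee_u$ is tempered ([S2, Theorem C], [S1, Theorem 2.1]).
* For a twisted graded Hecke algebra with positive parameters, the irreducible tempered modules with real central character restrict to a $\mathbb Z$-basis of the Grothendieck group of the twisted group algebra ([S3, Theorem 1.9], in the form used in [S1, Construction 2.4 and Theorem 2.5]).

Temperedness is a condition on weights, so the normalization of the generators does not matter. Neither does the sign convention for roots, since $(a_\alpha,\rho_\alpha)\mapsto(-a_\alpha,-\rho_\alpha)$ preserves (6.1).

## 7. A bimodule between $J$ and $A$

**Proposition 7.1.** *There is a $(J,A)$-bimodule $N$, finitely generated over $J$, with the following properties.*

1. *$N$ is $Z$-central for some structure of finite $Z$-algebra on $J$.*
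2. *For every simple $J$-module $S$ lying over a unitary point, $[S\otimes_J^LN]=(S|_H)^0$.*

*Proof.* We treat one factor $J_{\mathfrak d}$ and then take the direct sum. Take $\mathfrak d=(M,\delta)$ with $M$ standard and $Q$ as in §5, and use the notation of §4.

**Step 1: deforming the induced family.** Let $t=ue^\lambda$ represent the central character of $\mathcal E_M(\delta)$. Let $\mathbf E$ be its deformation given by Lemma 6.1(2) for $M$. Let $\mathbf Y=\mathbf E\otimes\mathcal O(X)$ be the family of twists of $\mathbf E$, and put
$$\mathbf V=\mathbf Y\otimes_{\mathbf H_M}\mathbf H .$$
This module is free of finite rank over $\mathcal O(X)_\Lambda$, and $\mathbf V_1=V_Q$. An element $z\in Z$ acts on it by the function $z(ue^{\epsilon\lambda}\chi)$ of $(\chi,\epsilon)$.

Put $d=\prod_{\alpha\in\Sigma\setminus\Sigma_M}\mathbf p_\alpha$. This element is central in $\mathbf H_M$, and acts on $\mathbf Y$ by a function $\bar d$. That function is a product of factors
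$$1-\zeta e^{\epsilon r}x(\chi),$$
with $|\zeta|=1$, $r\in\mathbb R$, and $x$ a nontrivial character of $X$.

Call a component of $\{\bar d=0\}$ *fixed* if $r=0$ and *moving* otherwise. A fixed component comes from a divisor $D\subset X$ that is a coset of a subtorus through a unitary point. Moving components contain no point $(\chi,1)$ with $\chi$ unitary.

**Step 2: intertwining operators.** Let $\gamma\in\Gamma$. By uniqueness of inertial support, its linear part comes from some $y\in\tilde W$ normalizing $M$. After multiplying $y$ by an element of $\tilde W_M$, we may assume $y\Sigma_M^+=\Sigma_M^+$.

Transport along $y$, combined with the unitary twist given by $\gamma(1)$, fixes the isomorphism class of $\delta$. It also preserves the conditions of Lemma 6.1(2), so it fixes the class of $\mathbf E$. Hence there is a $\Lambda$-linear automorphism $\phi_0$ of $\mathbf E$ such that $\phi=\phi_0\otimes\gamma$ satisfies
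$$\phi(vh)=\phi(v)\,yhy^{-1}\qquad(v\in\mathbf Y,\ h\in\mathbf H_M).$$
The element $y$ commutes with $d$, so $\gamma(\bar d)=\bar d$. Also $dy\in\mathbf H$, because $\operatorname{inv}(y)\subset\Sigma\setminus\Sigma_M$. Therefore
$$\iota(v\otimes h)=\bar d^{-1}\phi(v)\otimes dyh$$
defines a $\gamma$-semilinear, $\mathbf H$-linear endomorphism of $\mathbf V[\bar d^{-1}]$. It is multiplicative in $(y,\phi)$, hence invertible.

If $\gamma=1$, then $y\in\tilde W_M$ has length zero, and $v\mapsto\phi_0(v)y$ is an automorphism of $\mathbf E$. So in that case $\iota$ is a scalar in $\Lambda^\times$. Thus the operators $\iota$ form a central extension of $\Gamma$ by $\Lambda^\times$.

Since $\Lambda^\times/\mathbb C^\times$ is uniquely divisible, this extension contains a subgroup $\tilde\Gamma$ that is a central extension of $\Gamma$ by $\mathbb C^\times$.

**Step 3: removing the fixed singularities.** We claim that along each fixed component $D$, the lattice $\iota\mathbf V$ is a scalar multiple of $\mathbf V$.

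Take a general unitary point $\chi\in D$. Then $|\Gamma_\chi|\le2$, and no other component of $\{\bar d=0\}$ passes through $(\chi,1)$. By (F3), the fibre of $V_Q$ at $\chi$ is semisimple and multiplicity-free. So some $h\in\mathbf H$ acts on it with distinct eigenvalues.

Work over the complete local ring at $(\chi,1)$, and let $x$ be a local equation of $D$. There $\mathbf V$ is a direct sum of eigenlines $\mathbf V^{(i)}$ of $h$, and the projections are polynomials in $h$. The lattice $\iota\mathbf V$ is free and $h$-stable, and it equals $\mathbf V$ after inverting $x$. Hence
$$\iota\mathbf V=\bigoplus_ix^{m_i}\mathbf V^{(i)}$$
for some integers $m_i$.

At $\epsilon=1$, the operator $\iota$ induces $\gamma$ on $\mathcal B_{\rm gen}$. The order $\mathcal B$ is $\Gamma$-stable and equals $\operatorname{End}V_Q$ at all unitary points. So $V_Q$ and $\iota V_Q$ have the same endomorphism ring at $\chi$. All $m_i$ are therefore equal, which proves the claim.

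The common exponents define a 1-cocycle of $\Gamma$ with values in the permutation module on the fixed components. This cocycle is a coboundary, and every divisor on $X$ is principal. So there is $g\in\mathbb C(X)^\times$, with divisor supported on the fixed components, such that $g\mathbf V$ is $\tilde\Gamma$-stable off the moving components. Here we use that free lattices agreeing in codimension one are equal.

**Step 4: the bimodule.** Put
$$\mathbf F=\sum_{\iota\in\tilde\Gamma}\iota(g\mathbf V)\subset\mathbf V[\bar d^{-1}].$$
This is a finitely generated torsion-free $\mathcal O(X)_\Lambda$-module, stable under $\tilde\Gamma$ and $\mathbf H$. It equals $g\mathbf V$ near every point $(\chi,1)$ with $\chi$ unitary.

Take the $\mathcal B$-submodule of $V_Q\otimes\mathbb C(X)$ generated by the image of $\mathbf F_1$, and let $\mathcal V$ be its reflexive hull. Locally on $X$, every $\mathcal B$-lattice is a fractional ideal times a free lattice. So $\mathcal V$ is a $\tilde\Gamma$-equivariant vector bundle with $\operatorname{End}\mathcal V=\mathcal B$. The map $\mathbf F_1\to\mathcal V$ is an isomorphism near all unitary points. Define
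$$\mathbf N=\operatorname{Hom}_{\mathcal O(X)}(\mathcal V,\mathbf F)^\Gamma,\qquad N=\mathbf N_0 .$$
Then $\mathbf N$ is a $(J_{\mathfrak d},\mathbf H)$-bimodule. It is finitely generated over $\mathcal O(X)^\Gamma_\Lambda$ and torsion-free over $\Lambda$. So $N$ is a $(J_{\mathfrak d},A)$-bimodule, finitely generated over $J_{\mathfrak d}$.

An element $z\in Z$ acts on $\mathbf N$ by $z(ue^{\epsilon\lambda}\chi)$. This function is $\Gamma$-invariant, because $\tilde\Gamma$ commutes with $\mathbf H$. At $\epsilon=0$ we obtain a finite homomorphism $Z\to\mathcal O(X)^\Gamma$, namely $z\mapsto z(u\chi)$. This proves (1).

The functor $\operatorname{Hom}(\mathcal V,-)^\Gamma$ is exact. It therefore gives a map of $(J_{\mathfrak d},H)$-bimodules $\mathbf N_1\to J_{\mathfrak d}$, which is an isomorphism near unitary points.

Let $S$ be a simple module lying over a unitary point $\chi$. The groups $\operatorname{Tor}_i^J(S,\mathbf N)$ vanish for large $i$, by Proposition 4.1. They are finitely generated over $\Lambda$ and have type $t\chi$. Applying Lemma 6.1(1) to them gives
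$$[S\otimes^L_J\mathbf N_0]=[S\otimes_J^L\mathbf N_1]^0=(S|_H)^0 .$$
This proves (2). ∎

## 8. End of the proofs

**Proof of Theorem A(2).** Using (4.1), define
$$\xi=[J]^{-1}\circ[N]:U(A)\to U(H).$$
By Propositions 4.1 and 7.1, $\xi^*(E)=E^0$ for every tempered $E$.

We claim that for standard $M$, irreducible tempered $\tau$ with inertial support $[L,\sigma]_M$, and every $\chi\in X(M)$,
$$\xi^*\big[I_Q^G(\tau\otimes\chi)\big]=\big[(\tau^0\otimes\chi)\otimes_{A_M}A\big].\tag{8.1}$$

If $\chi$ is unitary, the induced representation is tempered. Then (8.1) follows from Lemma 6.1(1) applied to $(\boldsymbol\tau\otimes\chi)\otimes_{\mathbf H_M}\mathbf H$, where $\boldsymbol\tau$ is the deformation of $\tau$.

For general $\chi$, regard the induced family as a morphism $[V]:U(H)\to U(\mathcal O(X(M)))$. The composite $[V]\circ\xi$ is represented by bimodule complexes that are perfect over $\mathcal O(X(M))$. So the trace of any $a\in A$ on the left side of (8.1) is a regular function of $\chi$. The same holds for the right side. Unitary characters are Zariski dense, and traces determine classes in $\mathrm R(A)$. This proves (8.1).

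Choose $\Sigma^+$-dominant representatives $\chi$ for the orbits of the linear part of $W$ on positive characters of $L$. Let $M_\chi$ be the Levi subgroup whose roots are those with $x_\alpha(\chi)=1$. It is standard, and $W_{M_\chi}$ is the stabilizer of $\chi$.

By (F4) and uniqueness of inertial support, twisting by $\chi$ and inducing gives an isomorphism
$$\bigoplus_\chi\mathrm R_{\rm temp}(H_{M_\chi})\xrightarrow{\ \sim\ }\mathrm R(H).$$
By Clifford theory, the same operations give an isomorphism
$$\bigoplus_\chi\mathrm R_{\rm un}(A_{M_\chi})\xrightarrow{\ \sim\ }\mathrm R(A).$$
By (8.1), $\xi^*$ is the direct sum of the maps $\tau\mapsto\tau^0$ for the groups $M_\chi$. These are bijective by Theorem 6.2.

Hence $[N]^*:\mathrm R(J)\to\mathrm R(A)$ is bijective. Let $Z_0\subset Z$ be a Noether normalization. The algebra $A$ is regular. It is projective over $Z_0$, because $T$ is smooth and connected. By Proposition 7.1(1) and Remark 2.1, Theorem C applies over $Z_0$. So $[N]$ is an isomorphism, and therefore so is $\xi$.

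Finally, $A^{op}\cong A_{\mathfrak s}$, and $H^{op}$ is Morita equivalent to $\mathcal H(G,K)^{\mathfrak s}$. ∎

**Proof of Corollary B.** Part (1) follows from the universal property of $U$. For (2) and (3), sum over $\mathfrak s$ and let $K$ shrink. This is allowed because $K_n$, $HH_n$ and $HC_n$ commute with filtered colimits. ∎

**Compatibility with families.** The isomorphism of [S1] is characterized by its compatibility with algebraic families of representations. Ours has the same property. Let $V$ and $V^0$ be the families on the two sides of (8.1), over $X=X(M)$. The classes $[V]\circ\xi$ and $[V^0]$ have the same traces, so they agree in $\operatorname{Hom}(U(A),U(\mathbb C(X)))$. Since $\Omega^n(X)$ embeds in the space of rational $n$-forms,
$$HH_n(V)\circ HH_n(\xi)=HH_n(V^0):HH_n(A)\to\Omega^n(X).$$

**There is no derived equivalence in general.** A derived equivalence identifies the centres. It also identifies the categories of complexes with finite length homology supported at corresponding maximal ideals. So it preserves the number of simple modules with a given central character. In the Iwahori block of $GL_3$, four irreducible representations share the cuspidal support of the trivial representation. The algebra $\mathcal O(T)\rtimes S_3$ has at most three simple modules with any given central character.
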